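\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\II{\mathcal{I}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Halphen's problem in projective spaces of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the leading term of the maximal genus of a non-degenerate curve of degree at most $d$ in $\P^r$, $r\geq 4$, that lies on no surface of degree less than $s$, provided $s\to\infty$ and $s=o(d^{2/3})$. In $\P^4$ no such curve exists once $s$ exceeds a constant times $d^{2/3}$. The answer is an explicit function with infinitely many phases, one for each degree of a threefold carrying the extremal curves. As $d/s^2$ tends to zero it becomes $3d^2/2s$, three times the classical leading term. The proof combines Castelnuovo's method with Harder--Narasimhan filtrations of extensions of ideal sheaves on threefolds.
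\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Halphen asked for the largest genus of a space curve of degree $d$ that lies on no surface of degree less than $k$. The leading terms of the known constructions are governed by the continuous function
\[
\varphi(\delta)=
\begin{cases}
\dfrac1\delta-\dfrac1{6\delta^2} & \text{if } 0<\delta\leq \frac13,\\[2ex]
\dfrac{1+\sqrt{12\delta-3}}{4\delta} & \text{if } \frac13\leq\delta\leq1,\\[2ex]
\dfrac12+\dfrac1{2\delta} & \text{if } \delta\geq1.
\end{cases}
\]
It increases up to $\varphi(\frac13)=\frac32$ and then decreases towards $\frac12$. The three intervals are traditionally called Ranges A, B and C.

\begin{thm}[Gruson--Peskine, Hartshorne--Hirschowitz, Ballico--Ellia]
\label{thm:P3}
Let $k\to\infty$ and $d\geq k^2/5$. There are smooth connected curves in $\P^3$ of degree $d$, on no surface of degree less than $k$, with genus at least $(\varphi(d/k^2)-o(1))\,d^2/k$.
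\end{thm}

These curves have maximal genus in Ranges A and C (\cite{BE,GP,Har80}), and Hartshorne and Hirschowitz conjectured the same in Range B (\cite{HH}). Macr\`i and Schmidt \cite{MS} approached this conjecture by wall-crossing in the derived category, and carried the Range C bound over to principally polarized abelian threefolds of Picard rank one.

For curves in $\P^r$ the corresponding problem was studied by Eisenbud and Harris \cite{EH} and by Chiantini, Ciliberto and Di Gennaro \cite{CCD}; see also \cite{DF}. For a curve on no surface of degree less than $s$, they bound the genus by $d^2/2s$ plus terms of lower order in $d$, assuming that $d$ is large with respect to $s$. This is an analogue of Range C. The goal of this article is to find out what happens when $d$ is comparable to $s^2$ or smaller.

\subsubsection*{The main theorem}

We work over $\C$. Let $G_r(d,s)$ be the maximal geometric genus of an integral non-degenerate curve $C\subset\P^r$ of degree at most $d$ that is contained in no surface of degree less than $s$. For $x>0$ set
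\[
\gamma_r(x)=\max_{t\in\Z,\ t\geq r-2}\varphi(tx).
\]

\begin{thm}[See Section \ref{sec:main}]
\label{thm:main}
Fix $r\geq4$. If $s\to\infty$ and $s^3/d^2\to0$, then
\[
G_r(d,s)=\left(\gamma_r\!\left(\frac d{s^2}\right)+o(1)\right)\frac{d^2}s .
\]
The leading term is attained by smooth curves.
\end{thm}

The integer $t$ is the degree of a threefold through the curve. There are three regimes.
\begin{itemize}
\item For $d\geq s^2/(r-2)$ the formula reads $\frac{d^2}{2s}+\frac{ds}{2(r-2)}$. This is the shape of the bound in \cite{CCD}.
\item For $s^2/3(r-2)\leq d\leq s^2/(r-2)$ the best threefolds still have the minimal degree $r-2$, but the genus follows the Hartshorne--Hirschowitz function.
\item Below that range the optimal $t$ is one of the two integers next to $s^2/3d$, and $\gamma_r$ oscillates. It returns to $\frac32$ whenever $d=s^2/3t$. In particular,
\[
G_r(d,s)\sim\frac{3d^2}{2s}\qquad\text{for } s^{3/2}\ll d\ll s^2 .
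\]
\end{itemize}
For example, let $r=4$ and $d\sim s^2/9$. The maximal genus is asymptotic to $\frac32d^2/s$ and is reached on cubic threefolds. Curves on quadric threefolds cannot do better than $\frac98d^2/s$.

Every curve in $\P^4$ lies on a surface of degree $O(d^{2/3})$, see Remark \ref{rem:P4}. For $r=4$ and large $s$, Theorem \ref{thm:main} therefore leaves out only the window in which $s$ is comparable to $d^{2/3}$. In that window, and beyond it for $r\geq5$, we obtain only the order of magnitude (Proposition \ref{prop:order}). We also do not determine the lower order terms.

\subsubsection*{Strategy of the proof}

The upper bound comes from two statements. The first one produces subvarieties of small degree through any curve of large genus.

\begin{thm}[See Section \ref{sec:finding}]
\label{thm:dichotomy}
Let $r\geq4$ and $\varepsilon>0$. There is a constant $M$ such that every integral curve $C\subset\P^r$ of degree $d$ and geometric genus $g\geq Md^{4/3}$ satisfies one of the following.
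\begin{enumerate}[(i)]
\item $C$ lies on a surface of degree at most $(\frac12+\varepsilon)d^2/g$.
\item $C$ lies on a surface of degree at most $(\frac32+\varepsilon)d^2/g$ and on an integral threefold of degree at most $Md^3/g^2$.
\end{enumerate}
\end{thm}

This settles the upper bound if $d/s^2$ tends to $0$ or to $\infty$. In the remaining case the curve lies on a threefold of bounded degree. That threefold varies with the curve, and we control neither its singularities nor its class group. The second statement is uniform enough to be applied to its resolution. Write $\Phi(\delta)=\delta^2\varphi(\delta)$, an increasing function.

\begin{thm}[See Section \ref{sec:threefolds}]
\label{thm:threefold}
Let $X$ be a smooth projective threefold with a very ample divisor $H$, let $t=H^3$, and let $k\in\Z_{>0}$. Let $C\subset X$ be an integral curve of degree $d=H\cdot C\leq Mk^2$. Assume that $H^2\cdot S\geq tk$ for every effective divisor $S$ containing $C$. Then
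\[
p_a(C)\leq tk^3\,\Phi\!\left(\frac d{tk^2}\right)+O(k^{5/2}),
\]
where the implied constant depends only on $t$ and $M$.
\end{thm}

For $X=\P^3$ this is the leading term predicted by Hartshorne and Hirschowitz. Other genus bounds on threefolds can be found in \cite{MS,Liu,LLPZ,DRS}.

The idea of \cite{MS} is to let a Harder--Narasimhan filtration select the relevant extensions of $\II_C$ by line bundles. We follow this idea, but use slope stability of a single extension of large rank in place of tilt stability. No inequality for $\ch_3$ is needed as an input. Factors of rank one are controlled by the hypothesis, and factors of rank at least three by the Bogomolov inequality. For rank two we prove an asymptotic version, on any threefold, of Hartshorne's theorem on the first section of a reflexive sheaf (\cite[Theorem 0.1]{Hts}). The proof of Theorem \ref{thm:dichotomy} combines Castelnuovo's method with the interpolation theorem of Chardin and Philippon. The use of the latter to descend along a chain of subvarieties is familiar from incidence geometry (\cite{BS,Wal}).

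\subsubsection*{Notation}

\begin{center}
\begin{tabular}{r l}
$h_V$ & Hilbert function of a subvariety $V\subset\P^r$\\
$K$ & canonical divisor of the threefold $X$\\
$\deg F$ & $H^2\cdot\ch_1(F)/t$, for a sheaf or a divisor $F$ on $X$\\
$\mu(F)$ & the slope $\deg F/\rk F$\\
$q(F)$ & $H\cdot\ch_2(F)/t$\\
$a_+$ & $\max\{a,0\}$
\end{tabular}
\end{center}
Degrees and slopes on a surface in $|H|$ are divided by $t$ as well.

\section{Background}

\subsection{Slope stability}

Let $(X,H)$ be as in Theorem \ref{thm:threefold}. The Bogomolov inequality and the Hodge index theorem show that a slope semistable torsion-free sheaf $F$ satisfies
\begin{equation}
\label{eq:BG}
q(F)\leq\frac{(\deg F)^2}{2\rk F}=\frac{\mu(F)\deg F}2 .
\end{equation}
The same holds after formally twisting $F$ by a rational divisor. We also use the Grauert--M\"ulich theorem in the following form.

\begin{thm}[{\cite[Theorem 3.1.2]{HL}}]
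\label{thm:GM}
If $F$ is slope semistable and $W\in|H|$ is general, then consecutive slopes in the Harder--Narasimhan filtration of $F|_W$ differ by at most $1$.
\end{thm}

\subsection{Hilbert functions}

\begin{thm}[{Chardin--Philippon, \cite[Corollaire 3]{CP}}]
\label{thm:CP}
Let $V\subset\P^r$ be an irreducible component, of dimension $j$ and degree $v$, of the zero set of some forms of degree at most $m$. For $l>(r-j)(m-1)$,
\[
h_V(l)\geq v\binom{l-(r-j)(m-1)+j}{j}.
\]
In particular, $h_V(l)\geq v(l-rm)^j/j!$ for $l\geq rm$.
\end{thm}

\subsection{Space curves}

Theorem \ref{thm:P3} summarizes the following three existence results. In each case the curve is smooth and connected, has degree $d$, and lies on no surface of degree less than $k$. Put $g_A=d(k-1)+1-\binom{k+2}3$.
\begin{enumerate}[(A)]
\item If $k\gg0$ and $\frac16(k^2+4k+6)\leq d<\frac13(k^2+4k+6)$, the genus $g_A$ occurs (\cite{BE}).
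\item If $\frac13(k^2+4k+6)\leq d\leq k(k-1)$, a genus at least $g_A+\binom{f-k+4}3$ occurs. Here $f\in[k-1,2k-6]$ is an integer with $d=\frac13(k^2-kf+f^2)+O(k)$ (\cite{HH}; the exact formulas are recalled in \cite[Section 1]{MS}).
\item If $d>k(k-1)$, the genus $\frac{d^2}{2k}+\frac{d(k-4)}2+O(k^2)$ occurs (\cite{GP}).
\end{enumerate}
To compare (B) with $\varphi$, note that for $y\in[0,1]$
\begin{equation}
\label{eq:Phi}
\Phi(\delta)=\delta-\frac16+\frac{y^3}6\qquad\text{if } 3\delta=1+y+y^2 .
\end{equation}

\section{Bounds on threefolds}
\label{sec:threefolds}

In this section we prove Theorem \ref{thm:threefold}. The pairs $(X,H)$ with $H^3=t$ form a bounded family. Hence there is an integer $c=c(t)$ such that $cH\pm K$ are ample, and the Chern numbers of $(X,H)$ are bounded. All implied constants depend only on $t$ and $M$.

\subsection{Stable rank two sheaves}

Let $\tilde\mu$ and $\tilde q$ be the invariants $\mu$ and $q$ of the formal twist by $-K/2$. For $F$ of rank two define
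\[
\Delta(F)=\tilde\mu(F)^2-\tilde q(F).
\]
This number does not change under twisting by $H$. For reflexive $F$ it does not change under $F\mapsto F^\vee(K)$ either. By \eqref{eq:BG} it is non-negative if $F$ is semistable.

\begin{prop}
\label{prop:rank2}
There is a constant $A=A(t)$ with the following property. Let $x\in\frac1{2t}\Z_{\geq0}$, and let $F$ be a torsion-free sheaf of rank two all of whose rank one subsheaves have degree at most $\mu(F)-x$. Then
\[
\Delta(F)\geq\frac{x^2}3-Ax .
\]
\end{prop}

\begin{proof}
The implied constants below do not depend on $A$, which we take large. Choose a counterexample with $x$ minimal. Passing to the double dual, we may assume that $F$ is reflexive. Since $F$ is semistable, $\Delta:=\Delta(F)\geq0$, and so $x>3A$.

Let $F_1$ be the twist of $F$ by a multiple of $H$ with slope in $[x-1,x)$. Choose $m\in\Z$ such that $F_2=F_1^\vee(K+mH)$ has slope in $[x-1,x)$ too. Then $m=2x+O(1)$. Both sheaves are twists of $F$ by line bundles, so their rank one subsheaves have negative degree and $H^0(F_i)=0$. Moreover, $\Delta(F_i)=\Delta$.

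The sheaf $\mathcal Ext^1(F_1,\OO)$ has finite length and the higher ones vanish. Serre duality therefore gives $\chi(F_2)\geq-\chi(F_1(-m))$. For general $W\in|H|$, Riemann--Roch on $W$ yields
\begin{align*}
\chi(F_1)+\chi(F_2)&\geq\sum_{j=0}^{m-1}\chi(F_1(-j)|_W)
=\sum_{j=0}^{m-1}\Big(t\big(\tilde\mu(F_1)-\tfrac12-j\big)^2-t\Delta+O(1)\Big)\\
&=2tx\Big(\frac{x^2}3-\Delta\Big)+O(x^2)>0 .
\end{align*}
Thus one sheaf $G\in\{F_1,F_2\}$ has $H^2(G)\neq0$. By Serre duality there is a non-split extension
\[
0\to\OO(K)\to E\to G\to0 .
\]
The sheaf $E$ is reflexive, with $\deg E=2x+O(1)$ and $\tilde q(E)>\frac23x^2+Ax+O(x)$. By \eqref{eq:BG} it is not semistable. Let $E'$ be its maximal destabilizing subsheaf, so that $\mu(E')>\mu(E)=\frac23x+O(1)$.

Rank one subsheaves of $E$ have degree at most $(\deg K)_+$, so $E'$ has rank two. If $E'$ met $\OO(K)$, its degree would be at most $\deg K$. Hence $E'$ injects into $G$. Put $\tau=\deg G-\deg E'\geq0$. If $\tau=0$, the reflexive sheaves $E'$ and $G$ agree and the extension splits. Therefore $\tau\geq1/t$. The rank one sheaf $N=E/E'$ has degree $\tau+\deg K<\mu(E)$, which gives $\tau\leq\frac23x+O(1)$.

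Now $E'$ satisfies the hypothesis of the proposition with $x'=x-\tau/2\in(0,x)$. By \eqref{eq:BG} we have $\tilde q(N)\leq\tau^2/2+O(\tau)$, and so
\[
\Delta(E')=\Big(\tilde\mu(G)-\frac\tau2\Big)^2-\tilde q(G)-\tilde q(\OO(K))+\tilde q(N)
\leq\Delta-x\tau+\frac34\tau^2+O(\tau).
\]
Using $\Delta<x^2/3-Ax$, we obtain
\[
\Delta(E')-\Big(\frac{x'^2}3-Ax'\Big)<\tau\Big(-\frac23x+\frac23\tau-\frac A2+O(1)\Big)<0 .
\]
This contradicts the minimality of $x$.
\end{proof}

\subsection{Extensions of the ideal sheaf}

Let $C$ be as in Theorem \ref{thm:threefold}, and put $D=d/t$. We may assume that $k$ is large, since otherwise $d$ and $p_a(C)$ are bounded. For an integer $l\geq k$ let
\[
L=lH-K,\qquad \ell=\deg L=l+O(1).
\]
The divisor $L$ is ample. By Kodaira vanishing,
\[
N_l:=\Ext^1(\II_C(L),\OO_X)=H^0(\omega_C(-l))=H^1(\OO_C(l))^\vee .
\]
Set $\beta_l=\dim N_l-\dim N_{l+1}$. If $h\in H^0(\OO(H))$ is general and $\Gamma=C\cap\{h=0\}$, then $N_l/hN_{l+1}$ embeds into $H^0(\omega_C(-l)|_\Gamma)$. Multiplying by a second general section shows that $\beta_l$ is non-increasing in $l$.

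A non-zero subspace $U\subset N_l$ defines an extension
\begin{equation}
\label{eq:ext}
0\to U^\vee\otimes\OO_X\to E\to\II_C(L)\to0,\qquad \deg E=\ell,\quad q(E)=\frac{\ell^2}2-D+O(1).
\end{equation}

\begin{lem}
\label{lem:rank1}
Every rank one subsheaf $F\subset E$ has degree at most $(\ell-k)_+$.
\end{lem}

\begin{proof}
We may assume that $F$ is saturated and of positive degree. Then $F$ injects into $\II_C(L)$, and the map $F^{\vee\vee}\to\OO(L)$ vanishes on a divisor $S$ of degree $\ell-\deg F$. A non-zero element of $U$ generates $\omega_C$ at the generic point of $C$. Hence $E$ is free at that point, and so is $F$. It follows that $C\subset S$, and thus $\deg S\geq k$.
\end{proof}

\begin{lem}
\label{lem:speciality}
If $N_l\neq0$, then $l=O(k)$.
\end{lem}

\begin{proof}
Take $U$ of dimension one. If $E$ is semistable, \eqref{eq:BG} gives $\ell^2/4\leq D+O(1)$. Otherwise its Harder--Narasimhan factors have degrees $\mu>\ell/2$ and $\ell-\mu$, and $\ell-\mu\geq k$ by Lemma \ref{lem:rank1}. Then \eqref{eq:BG} gives $\ell k/2\leq\mu(\ell-\mu)\leq D+O(1)$. In both cases we conclude from $D=O(k^2)$.
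\end{proof}

Assume from now on that $\beta:=\beta_l>0$. Choose $U$ complementary to $hN_{l+1}$ for one, hence for general, $h$. Let $E^+\subset E$ be the part of the Harder--Narasimhan filtration with slopes greater than $\sqrt l$, and let $Q=E/E^+$.

By \eqref{eq:ext}, all quotients of $E$ and of its general hyperplane section have non-negative degree. So all subsheaves have degree at most $\ell$, and $\rk E^+=O(\sqrt k)$. A subsheaf $F\subset E$ of positive degree maps non-trivially to $\II_C(L)$. If $F$ is saturated, then $E/F$ is generically generated by $U^\vee$, and its determinant is effective of degree at most $\ell$. Since $cH\pm K$ are ample, we get
\begin{equation}
\label{eq:Kterm}
H\cdot K\cdot c_1(F)=O(k)
\end{equation}
for every step $F$ of the filtration of $E^+$.

\begin{lem}
\label{lem:increment}
We have
\[
\frac\beta t\leq D-\frac{l^2}2+q(E^+)+O(k^{3/2}).
\]
\end{lem}

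\begin{proof}
Let $W=\{h=0\}$ be general and let $j=\lceil3\sqrt l\,\rceil$.

We first bound the slopes of $Q|_W$. Let $E_i$ be a Harder--Narasimhan factor of $Q$, and suppose that $E_i|_W$ has exactly $p$ Harder--Narasimhan slopes greater than $\sqrt l$. The corresponding subsheaf of $E_i|_W$ has degree at least $p\sqrt l$. So does its preimage in $E|_W$, because all factors of $E$ have non-negative degree. Hence $p\leq\ell/\sqrt l$. Since $\mu(E_i)\leq\sqrt l$, Theorem \ref{thm:GM} shows that the largest slope of $E_i|_W$ is at most $\sqrt l+p$. Thus $\mu_{\max}(Q|_W)\leq2\sqrt l+1$, and Serre duality gives
\[
\Ext^2(Q|_W,\OO_W(j))=0 .
\]

Next, restrict \eqref{eq:ext} to $W$. As $\Hom(\II_\Gamma(L),\OO_W(j))=0$, we get an exact sequence
\[
0\to\Hom(E|_W,\OO_W(j))\to U\otimes H^0(\OO_W(j))\xrightarrow{\ \partial\ }\Ext^1(\II_\Gamma(L),\OO_W(j)).
\]
By our choice, $U$ embeds into $H^0(\omega_C(-l)|_\Gamma)=H^0(\mathcal Ext^1(\II_\Gamma(L),\OO_W))$. So $\partial$ is injective on $U\otimes f$ for any section $f$ of $\OO_W(j)$ without zeros on $\Gamma$. Therefore $\partial$ has rank at least $\beta$, and
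\[
\beta\leq\beta\,h^0(\OO_W(j))-\dim\Hom(Q|_W,\OO_W(j))\leq\beta\,\chi(\OO_W(j))-\chi(Q|_W,\OO_W(j)).
\]
Since $\rk Q=\beta+1-\rk E^+$, Riemann--Roch turns this into
\[
\beta\leq(\rk E^+-1)\,\chi(\OO_W(j))+c_1(Q|_W)\cdot\big(jH-\tfrac12K_W\big)-t\,q(Q).
\]
By \eqref{eq:Kterm} and $\rk E^+=O(\sqrt k)$, the first two terms are $O(k^{3/2})$. Finally, $q(Q)=q(E)-q(E^+)$.
\end{proof}

\begin{lem}
\label{lem:smallQ}
If $E^+\neq0$ and $\deg Q<k$, then $\beta/t\leq(\deg Q)^2/2+O(k^{3/2})$.
\end{lem}

\begin{proof}
The image of $E^+$ in $\II_C(L)$ has the form $\II_Y(L-S)$, with $S$ effective and $Y$ of codimension at least two. The kernel $F$ is a subsheaf of a trivial bundle, and $\deg Q=\deg S-\deg F$. The Harder--Narasimhan factors of $F$ have non-positive degree, so \eqref{eq:BG} gives $q(F)\leq(\deg F)^2/2\leq(\deg Q)^2/2$.

Moreover, $\deg S\leq\deg Q<k$. Hence $C\not\subset S$, and therefore $C\subset Y$. The Hodge index theorem yields
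\[
q(\II_Y(L-S))\leq\frac{(\ell-\deg S)^2}2-D\leq\frac{\ell^2}2-D .
\]
Add the two estimates and apply Lemma \ref{lem:increment}.
\end{proof}

\subsection{Bounding the arithmetic genus}

Write $z=l-k$ and $a=\deg E^+=\ell-\deg Q$. If $E^+\neq0$, let $E_1$ be its first Harder--Narasimhan factor and put $\mu=\mu(E_1)$. By \eqref{eq:BG},
\begin{equation}
\label{eq:qplus}
q(E^+)\leq q(E_1)+\frac{\mu(a-\deg E_1)}2\leq\frac{\mu a}2 .
\end{equation}

\begin{lem}
\label{lem:AB}
Assume $D\leq k^2$. Define $y\in[0,k]$ by $k^2+ky+y^2=3D$ if $3D\geq k^2$, and let $y=0$ otherwise. For $0\leq z\leq y$,
\[
\frac{\beta_l}t\leq\frac{(y-z)^2}2+O(k^{3/2}).
\]
\end{lem}

\begin{proof}
If $E^+\neq0$ and $\deg Q<y-z$, this follows from Lemma \ref{lem:smallQ}. Otherwise $a\leq b+2z+O(1)$, where $b=k-y$. We claim that
\begin{equation}
\label{eq:claim}
q(E^+)\leq\frac{b^2}6+bz+z^2+O(k).
\end{equation}
This is clear if $E^+=0$. There are three other cases.
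\begin{enumerate}[(i)]
\item Suppose that $\rk E_1=1$ or $\mu\leq z$. By Lemma \ref{lem:rank1} we have $\mu\leq z+O(1)$. Then \eqref{eq:qplus} gives $q(E^+)\leq bz/2+z^2+O(k)$.
\item Suppose that $\rk E_1\geq3$. Then $\mu\leq a/3$, so $q(E^+)\leq(b+2z)^2/6+O(k)$, which implies \eqref{eq:claim}.
\item Suppose that $\rk E_1=2$ and $\mu=z+x$ with $x>0$. From $2\mu\leq a$ we get $x\leq b/2+O(1)$. By Lemma \ref{lem:rank1}, the rank one subsheaves of $E_1$ have degree at most $\mu-x+O(1)$. Proposition \ref{prop:rank2} and \eqref{eq:Kterm} give $q(E_1)\leq\mu^2-x^2/3+O(k)$. Now \eqref{eq:qplus} yields
\[
q(E^+)\leq(z+x)^2-\frac{x^2}3+\frac{(z+x)(b-2x)}2+O(k)
=\frac{bx}2-\frac{x^2}3+z\Big(x+\frac b2\Big)+z^2+O(k).
\]
The last expression is increasing in $x$ on $[0,b/2]$, and its value at $x=b/2$ is the right hand side of \eqref{eq:claim}.
\end{enumerate}
We conclude with Lemma \ref{lem:increment}, the inequality $3D\leq k^2+ky+y^2$, and the identity
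\[
\frac{k^2+ky+y^2}3-\frac{(k+z)^2}2+\frac{b^2}6+bz+z^2=\frac{(y-z)^2}2 .\qedhere
\]
\end{proof}

\begin{lem}
\label{lem:C}
Assume $D\geq k^2$, and let $m=D/k$. For $k\leq l\leq k+m$,
\[
\frac{\beta_l}t\leq B(l)+O(k^{3/2}),\qquad\text{where}\quad
B(l)=\begin{cases}D-kl+\frac12k^2&\text{if } l\leq m,\\ \frac12(k+m-l)^2&\text{if } l\geq m.\end{cases}
\]
\end{lem}

\begin{proof}
Let $v=(l-m)_+$. Then $v\leq k$, $v\leq z$, and
\[
B(l)=D-\frac{l^2}2+\frac{z^2+v^2}2\geq\frac{(k-v)^2}2 .
\]
If $E^+\neq0$ and $\deg Q<k-v$, we can use Lemma \ref{lem:smallQ}. Otherwise $a\leq z+v+O(1)$. By Lemma \ref{lem:increment} it is enough to show $q(E^+)\leq(z^2+v^2)/2+O(k)$, and we may assume $E^+\neq0$.

If $\mu\leq a/2$, then \eqref{eq:qplus} gives $q(E^+)\leq a^2/4$, which suffices. If $\mu>a/2$, then $E_1$ has rank one, so $\mu\leq z+O(1)$. By \eqref{eq:BG} we have $2q(E^+)\leq\mu^2+(a-\mu)^2$. This is increasing in $\mu$ for $\mu\geq a/2$. Since $\mu\leq\min\{a,z+O(1)\}$, it is at most $z^2+v^2+O(k)$.
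\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threefold}]
No divisor in $|(k-1)H|$ contains $C$. Hence
\[
h^0(\OO_C(k))\geq h^0(\OO_X(k-1))=\frac{tk^3}6+O(k^2).
\]
By Riemann--Roch on $C$,
\[
p_a(C)\leq t\Big(Dk-\frac{k^3}6\Big)+\sum_{l\geq k}\beta_l+O(k^2).
\]
The sum has $O(k)$ non-zero terms by Lemma \ref{lem:speciality}. As $\beta_l$ is non-increasing, the terms beyond the ranges of Lemmas \ref{lem:AB} and \ref{lem:C} are $O(k^{3/2})$.

If $D\leq k^2$, the sum is therefore at most $ty^3/6+O(k^{5/2})$, and we conclude by \eqref{eq:Phi}. If $D\geq k^2$, it is at most
\[
t\int_k^{k+m}B(l)\,dl+O(k^{5/2})=t\Big(\frac{km(m-k)}2+\frac{k^3}6\Big)+O(k^{5/2}).
\]
This gives $p_a(C)\leq t(km^2+k^2m)/2+O(k^{5/2})$, as claimed.
\end{proof}

\section{Surfaces and threefolds through a curve}
\label{sec:finding}

In this section we prove Theorem \ref{thm:dichotomy}. Let $r\geq4$, and let $C\subset\P^r$ be an integral curve of degree $d$ and geometric genus $g>0$. Put
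\[
\sigma=\frac{d^2}{2g}\geq1 .
\]

\subsection{Castelnuovo's method}

The Hilbert function of $C$ grows no faster than that of a surface of degree $\sigma$.

\begin{lem}
\label{lem:castelnuovo}
For all $l\geq1$ we have $h_C(l)\leq\sigma\binom{l+2}2$.
\end{lem}

\begin{proof}
Let $h(l)=h^0(\tilde C,\OO(l))$, where $\tilde C$ is the normalization. Then $\alpha(l)=h(l)-h(l-1)$ is the number of conditions that a general hyperplane section imposes on $H^0(\tilde C,\OO(l))$. The monodromy group of that section is the full symmetric group. Castelnuovo's argument (\cite[Chapter III]{EH}) therefore gives
\[
\alpha(i+j)\geq\min\{d,\ \alpha(i)+\alpha(j)-1\}.
\]
Let $n_0$ be minimal with $\alpha(n_0)=d$, and put $u(l)=h(l)-l-1=\sum_{i=0}^l(\alpha(i)-1)$. For $l<n_0$, pairing $i$ with $l-i$ gives
\[
2u(l)\leq(l+1)(\alpha(l)-1)=(l+1)(u(l)-u(l-1)).
\]
So $\lambda(l)=u(l)/l(l+1)$ is non-decreasing for $1\leq l<n_0$.

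Given $l\geq1$, let $n=\max\{l,n_0-1\}$. Then $H^1(\tilde C,\OO(n))=0$, and
\[
g=(d-1)n-u(n)\leq dn-\lambda(l)n^2 .
\]
This forces $\lambda(l)\leq d^2/4g=\sigma/2$. Hence $h_C(l)\leq h(l)\leq l+1+\sigma l(l+1)/2\leq\sigma\binom{l+2}2$.
\end{proof}

\subsection{Base loci}

Let $Z_l$ be the zero set of all forms of degree $l$ vanishing on $C$. For $1\leq j\leq r$, let $m_j$ be the least $l\geq1$ such that all components of $Z_l$ containing $C$ have dimension at most $j$. Thus $1=m_r\leq\dots\leq m_1$.

If $V$ is a $j$-dimensional integral variety with $C\subset V\subset Z_l$ and $l\geq rm_j$, then $V$ is a component of $Z_{m_j}$ and $h_V(l)=h_C(l)$. Theorem \ref{thm:CP} and Lemma \ref{lem:castelnuovo} give
\begin{equation}
\label{eq:compare}
\deg V\cdot\frac{(l-rm_j)^j}{j!}\leq\sigma\,\frac{(l+2)^2}2 .
\end{equation}
In this inequality and below, $\deg V$ is the usual degree in $\P^r$.

\begin{lem}
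\label{lem:descent}
There is a constant $c_r\geq1$ such that for each $2\leq j\leq r$ the curve $C$ lies on an integral variety $V_j$ of dimension $j$ with
\[
\deg V_j\cdot m_{j-1}^{\,j-2}\leq c_r\sigma .
\]
\end{lem}

\begin{proof}
We use descending induction on $j$. Suppose that $m_{j-1}\geq4rm_j$, and let $l=m_{j-1}-1$. Then $Z_l$ has a $j$-dimensional component $V_j$ containing $C$. Since $l-rm_j\geq m_{j-1}/2$, the claim follows from \eqref{eq:compare}.

Suppose that $m_{j-1}<4rm_j$. If $j=r$, take $V_r=\P^r$. If $j<r$, some form of degree $m_j$ vanishes on $C$ but not on $V_{j+1}$. Let $V_j$ be a component through $C$ of the divisor it cuts on $V_{j+1}$. By B\'ezout's theorem,
\[
\deg V_j\cdot m_{j-1}^{\,j-2}\leq(4r)^{j-2}\deg V_{j+1}\cdot m_j^{\,j-1}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Assume $\varepsilon\leq1$, and let $\kappa=d/\sigma=2g/d$. The hypothesis implies
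\[
1\leq\sqrt\sigma\leq(2M)^{-3/2}\kappa .
\]
Lemma \ref{lem:descent} with $j=4$ gives $m_3\leq\sqrt{c_r\sigma}$. So $\kappa$ is large and $m_3/\kappa$ is small once $M$ is large. We first fix a small $\theta>0$ depending on $r$ and $\varepsilon$, and then take $M$ large.

Suppose that $m_2\leq\theta\kappa$. Let $v=\deg V_2\leq c_r\sigma$, and let $l$ be the largest integer less than $d/v$. Then $l\geq\kappa/c_r-1$. By B\'ezout's theorem, every form of degree $l$ vanishing on $C$ vanishes on $V_2$. Now \eqref{eq:compare} gives
\[
v\leq\sigma\left(\frac{l+2}{l-rm_2}\right)^2\leq(1+\varepsilon)\sigma .
\]
Thus (i) holds.

Suppose that $m_2>\theta\kappa$. Then $m_3/m_2$ is small. Let $V$ be a three-dimensional component of $Z_{m_2-1}$ containing $C$, and let $t$ be its degree. By \eqref{eq:compare} with $l=m_2-1$,
\[
tm_2\leq(3+\varepsilon)\sigma .
\]
Some form of degree $m_2$ vanishes on $C$ but not on $V$, so $C$ lies on a surface of degree at most $tm_2$. Moreover, $t\leq4\sigma/\theta\kappa=d^3/\theta g^2$. Thus (ii) holds.
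\end{proof}

The same lemma determines the order of magnitude of $G_r$ in a larger range.

\begin{prop}
\label{prop:order}
There is a constant $c=c(r)$ such that $G_r(d,s)\leq c\,d^2/s$ whenever $G_r(d,s)$ is defined, and $G_r(d,s)\geq d^2/cs$ whenever $d\geq c\,s^{(r-1)/(r-2)}$.
\end{prop}

\begin{proof}
The upper bound is the case $j=2$ of Lemma \ref{lem:descent}. For the lower bound, let $a=\max\{2,\lceil s^{1/(r-2)}\rceil\}$ and $k=\lfloor d/a^{r-2}\rfloor$. Then $k\geq a$ if $c$ is large. A smooth complete intersection of type $(a,\dots,a,k)$ is cut out by forms of degree at most $k$. By B\'ezout's theorem, every surface through it has degree at least $a^{r-2}\geq s$. Its genus is at least $a^{r-2}k(k-1)/2$.
\end{proof}

\begin{rem}
\label{rem:P4}
Let $r=4$, and let $a$ be the least degree of a hypersurface through $C$. From $h_C(l)\leq dl+1$ we get $a=O(d^{1/3})$. Comparing $dl+1$ with the Hilbert function of this hypersurface gives a second, coprime equation of degree $O(\sqrt{d/a})$. So $C$ lies on a surface of degree $O(d^{2/3})$.
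\end{rem}

\section{The maximal genus}
\label{sec:main}

\subsection{Curves on singular threefolds}

\begin{prop}
\label{prop:singular}
Fix $r$, $t$ and $x\in(0,\infty)$. Consider a sequence of integral curves $C\subset\P^r$ of degree $d$ and geometric genus $g$, each lying on an integral threefold $V$ of degree $t$ and on no surface of degree less than $s$. If $s\to\infty$ and $d/s^2\to x$, then
\[
g\leq(\varphi(tx)+o(1))\,\frac{d^2}s .
\]
\end{prop}

\begin{proof}
There is a constant $c=c(r,t)$ such that every $V$ admits the following data:
\begin{itemize}
\item a resolution $f\colon X\to V$ with $X$ projective, and a very ample divisor $A$ on $X$;
\item a possibly reducible surface $Z\subset V$ of degree at most $c$, outside of which $f$ is an isomorphism;
\item a positive integer $a\leq c$ such that $aN-A$ is equivalent to an effective divisor supported on $f^{-1}(Z)$, where $N=f^*\OO(1)$.
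\end{itemize}
For a single $V$ such data exist because $N$ is big. The threefolds $V$ are parametrized by a scheme of finite type. Spreading out from geometric generic points and noetherian induction give a uniform $c$.

For $s>c$ we have $C\not\subset Z$. Let $C'\subset X$ be the strict transform. Fix $n\geq1$, and consider the very ample divisor $H=nN+A$. Then
\[
n^3t\leq t':=H^3\leq(n+c)^3t,\qquad nd\leq d':=H\cdot C'\leq(n+c)d .
\]
A prime divisor $S\supset C'$ maps birationally onto a surface through $C$. Hence $H^2\cdot S\geq n^2s$, and Theorem \ref{thm:threefold} applies with $k=\lfloor n^2s/t'\rfloor$. It gives
\[
g\leq p_a(C')\leq\varphi\!\left(\frac{d'}{t'k^2}\right)\frac{d'^2}{t'k}+O_n(s^{5/2}).
\]
Up to factors $1+O(1/n)+o(1)$, we have $d'/t'k^2=tx$ and $d'^2/t'k=d^2/s$. Moreover, $s^{5/2}=o(d^2/s)$. Let first $s$ and then $n$ tend to infinity.
\end{proof}

\subsection{The upper bound}

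Assume that the upper bound in Theorem \ref{thm:main} fails. Then there are $\varepsilon>0$ and a sequence of curves with
\[
g\geq\big(\gamma_r(d/s^2)+3\varepsilon\big)\frac{d^2}s .
\]
By Proposition \ref{prop:order}, their degrees are bounded below by a fixed multiple of $d$. The function $x^2\gamma_r(x)=\max_t\Phi(tx)/t^2$ is increasing. We may therefore replace $d$ by the actual degree of the curve. After passing to a subsequence, $d/s^2$ has a limit $x\in[0,\infty]$.

Since $\gamma_r\geq\frac12$ and $s=o(d^{2/3})$, we have $g/d^{4/3}\to\infty$. So Theorem \ref{thm:dichotomy} applies. Case (i) would give a surface of degree less than $s$, so case (ii) holds. Thus $g\leq(\frac32+\varepsilon)d^2/s$, and the curve lies on an integral threefold of degree $t=O(s^2/d)$. As the curve is non-degenerate, $t\geq r-2$.

If $x=\infty$, there is no such $t$. If $x=0$, then $\gamma_r(d/s^2)\to\frac32$, which is a contradiction. If $0<x<\infty$, we may assume that $t$ is constant. Then Proposition \ref{prop:singular} contradicts $\varphi(tx)\leq\gamma_r(x)$. \qed

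\begin{rem}
The argument also locates the extremal curves. Suppose that $d/s^2\to x\in(0,\infty)$, and that a sequence of non-degenerate curves of degree $d$, on no surface of degree less than $s$, attains the leading term. Since $\gamma_r(x)>\frac12$, case (i) is again excluded. So almost all of these curves lie on a threefold whose degree $t$ maximizes $\varphi(tx)$.
\end{rem}

\subsection{Sharpness}

The examples are cyclic covers of space curves.

\begin{lem}
\label{lem:cover}
Let $C'\subset\P^3$ be a smooth connected curve of degree $d'$ and genus $g'$ that lies on no surface of degree less than $k\geq2$. Let $r\geq4$, $t\geq r-2$, and $s\leq\min\{tk,d'\}$. Then there is a smooth connected non-degenerate curve in $\P^r$ of degree $td'$ and genus at least $t(g'-1)+1$ that lies on no surface of degree less than $s$.
\end{lem}

\begin{proof}
Let $V=\P(1,1,t,t)$, with coordinates $x,y,z,w$. The line bundle $\OO(t)$ embeds it in $\P^{t+2}$ as a threefold of degree $t$. Consider the finite morphism
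\[
\pi=(x^t:y^t:z:w)\colon V\to\P^3 .
\]
Move $C'$ so that it is transversal to the first two coordinate planes and misses their intersection. Then $C=\pi^{-1}(C')$ is a cyclic cover of $C'$ of degree $t$, totally ramified at $2d'$ points. It is smooth and connected, has degree $td'$, and has genus at least $t(g'-1)+1$.

Let $P$ be a weighted form of degree $n<tk$ vanishing on $C$. Write
\[
P=\sum_{0\leq i,j<t}x^iy^jP_{ij}(x^t,y^t,z,w).
\]
The affine cone over $C$ is invariant under multiplying $x$ and $y$ by $t$-th roots of unity. So each $P_{ij}$ vanishes on $C'$. These forms have degree less than $k$, and hence $P=0$. Taking $n=t$ shows that $C$ is non-degenerate. A surface in $V$ defined by a form of degree $n$ has degree $n$ in $\P^{t+2}$. Therefore every surface in $V$ through $C$ has degree at least $tk$.

Now project to $\P^r$ from a general center. The projection embeds $C$. The join of $V$ with a point $p\in C$ has dimension at most $4\leq r$, so the center misses it. Thus $V$ maps finitely onto a threefold $V'$ of degree $t$, isomorphically over a neighborhood of the image of $p$. An integral surface in $V'$ through the curve lifts birationally to $V$, so it has degree at least $tk\geq s$. An integral surface through the curve that is not contained in $V'$ has degree at least $td'/t=d'\geq s$ by B\'ezout's theorem.
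\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $x=d/s^2$, and choose $t\geq r-2$ with $\varphi(tx)=\gamma_r(x)$. Since $\varphi$ increases up to $\frac13$ and decreases afterwards, $t$ is either $r-2$ with $tx\geq\frac13$, or one of the two integers next to $1/3x$. In particular, $tx\geq\frac29$ and $t=O(1+s^2/d)$.

Set $k=\lceil s/t\rceil$ and $d'=\lfloor d/t\rfloor$. The assumptions $s\to\infty$ and $s^3/d^2\to0$ imply
\[
k\to\infty,\qquad \frac{d'}s\to\infty,\qquad \frac{d'}{k^2}=(1+o(1))\,tx .
\]
Theorem \ref{thm:P3} provides a curve $C'\subset\P^3$ of degree $d'$, on no surface of degree less than $k$, with $g'\geq(\varphi(tx)-o(1))d'^2/k$. Lemma \ref{lem:cover} turns it into a smooth curve in $\P^r$ of degree between $d-t$ and $d$, on no surface of degree less than $s$, with genus at least
\[
(\varphi(tx)-o(1))\,\frac{td'^2}k=(\gamma_r(x)-o(1))\,\frac{d^2}s . \qedhere
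\]
\end{proof}

\end{document}
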